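# Equilibrium tails and failure of asymptotic independence for FIFO join the shortest queue networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jobs arrive at $N$ FIFO queues at rate $\alpha N$, $\alpha<1$, and each joins the shortest of $D$ randomly sampled queues. For mean-one service times with tail exponent $-\beta$, Bramson, Lu and Prabhakar found that the limiting equilibrium queue length has a doubly exponential, exponential or power law tail, according as $\beta$ is greater than, equal to or less than $D/(D-1)$. Their theorems assume an ansatz, namely that the queues become independent in equilibrium as $N\to\infty$.

We prove all three theorems without the ansatz. We also determine the exact exponential rate in the critical case and the exact asymptotics, including the constant, in the power law case. We then show that the ansatz is false. For every large $D$ and a suitable $\alpha<1$, asymptotic independence fails for an open set of service distributions, which contains smooth distributions with every tail exponent $\beta>1$.

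## 1. Introduction

A *join the shortest queue* (JSQ) network consists of $N$ single-server queues fed by a Poisson process of rate $\alpha N$, with $\alpha\in(0,1)$. An arriving job samples $D\ge2$ distinct queues uniformly and joins one with the fewest jobs, ties being broken uniformly. Service is first-in, first-out (FIFO), and service times are i.i.d. with a distribution $F$ on $(0,\infty)$ of mean $1$. The network has a unique equilibrium (Foss–Chernova [9], Bramson [5]). We write $P_k^{(N)}$ for the equilibrium probability that a given queue holds at least $k$ jobs.

For exponential $F$, Vvedenskaya et al. [14] proved that $P_k^{(N)}\to\alpha^{(D^k-1)/(D-1)}$. For general $F$, Bramson, Lu and Prabhakar [6] proposed the following ansatz.

> (1.1) In equilibrium, any fixed number of queues are asymptotically independent as $N\to\infty$, and each converges in law to a unique self-consistent distribution, the *equilibrium environment*.

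In [7], they proved it when $F$ has a decreasing hazard rate, and for general $F$ when $\alpha$ is small. In [8], they assumed it and derived the tail behavior described in the abstract. Aghajani–Ramanan [2] later obtained the limiting dynamics on bounded time intervals. For $F$ with a density, Agarwal–Ramanan [1] showed that these dynamics have a fixed point, that it is unique when $D=2$, and that it decays doubly exponentially when $\beta>D/(D-1)$. They left as a conjecture that the fixed point describes the equilibria of the networks.

This article has two aims: to obtain the tails of the actual equilibria without (1.1), and to decide (1.1) itself. Proposition 2.1 shows that there is always exactly one equilibrium environment; we denote its tail by $P_k^*$. In Theorems 1.1–1.3, **$P_k$ stands for any one of**
$$\liminf_{N\to\infty}P^{(N)}_k,\qquad \limsup_{N\to\infty}P^{(N)}_k,\qquad P_k^*,$$
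and $D\ge2$ and $\alpha\in(0,1)$ are arbitrary. We set $\bar F=1-F$ and $\bar F_I(t)=\int_t^\infty\bar F$, and consider the condition
$$\lim_{t\to\infty}\log\bar F(t)/\log t=-\beta.\tag{1.2}$$

**Theorem 1.1.** *Assume (1.2) with $\beta\in(D/(D-1),\infty]$. Then*
$$\lim_{k\to\infty}k^{-1}\log\log(1/P_k)=\log\gamma .$$
*Here $\gamma=D$ if $\beta=\infty$. Otherwise, writing $\beta-1=m+\theta$ with $m$ an integer and $\theta\in[0,1)$, $\gamma>1$ is the root of*
$$(D-1)\big(\gamma^{-1}+\dots+\gamma^{-m}+\theta\gamma^{-m-1}\big)=1.\tag{1.3}$$

This is the conclusion of Theorem 1.1 of [8], where $\log_D\gamma$ is called $q_D(\beta)$, with the hypothesis (1.1) removed. In the other two cases, we also strengthen the conclusion.

**Theorem 1.2.** *Let $\beta\in[1,D/(D-1))$, $a=(D-1)(\beta-1)$ and $\nu=(\beta-1)/(1-a)$.*

*(a) If (1.2) holds and $\beta>1$, then $\log(1/P_k)/\log k\to\nu$.*

*(b) If $\bar F_I$ is regularly varying with index $1-\beta$, then*
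$$P_k\sim\alpha\bar F_I(t_k),\qquad\text{where}\quad D\alpha^Dt_k\bar F_I(t_k)^{D-1}\sim(1-a)k .$$

In particular, $\bar F(t)\sim ct^{-\beta}$ gives
$$P_k\sim\Big(\frac{\alpha c}{\beta-1}\Big)^{1/(1-a)}\Big(\frac{\alpha D}{1-a}\Big)^{\nu}k^{-\nu},$$
where [8] obtained $k^{-\nu+o(1)}$ under (1.1).

For the critical case, let $E_0,E_1,\dots$ be independent mean-one exponential variables, and set
$$W(r)=\frac{\sum_{i\ge1}r^{(D-1)i}E_i}{\alpha(1+r+\dots+r^{D-1})},\qquad 0<r<1.$$

**Theorem 1.3.** *For each $c>0$, the equation*
$$\alpha c(D-1)\,\mathbb E\big[W(r)^{-1/(D-1)}\big]=1\tag{1.4}$$
*has a unique root $r(c)\in(0,1)$, which increases from $0$ to $1$ with $c$. If all limit points of $t^{D/(D-1)}\bar F(t)$, as $t\to\infty$, lie in $[c_1,c_2]\subset(0,\infty)$, then all limit points of $P_k^{1/k}$ lie in $[r(c_1),r(c_2)]$.*

So $\bar F(t)\sim ct^{-D/(D-1)}$ implies $P_k^{1/k}\to r(c)$. The upper and lower rates in [8] do not match. For $D=2$, (1.4) reads
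$$\alpha^2c\,(1+r)\log(1/r)=r.\tag{1.5}$$

The last theorem shows that these results could not have been obtained by proving the ansatz. Let $Z^1,Z^2$ be the lengths of two queues in equilibrium.

**Theorem 1.4.** *Let $q=e^{-250}$. For every large enough $D$, there are $\alpha\in(0,1)$ and a weak neighborhood $\mathcal N$ of $(1-q)\delta_0+q\delta_{1/q}$ such that, for every $F\in\mathcal N$ on $(0,\infty)$ with mean $1$,*
$$\liminf_{N\to\infty}\ \sup_k\big|\operatorname{Cov}\big(\mathbf 1\{Z^1\ge k\},\mathbf 1\{Z^2\ge k\}\big)\big|>0 .$$
*In particular, (1.1) is false.*

The set $\mathcal N$ contains two-point distributions, as well as smooth distributions satisfying the tail hypotheses of each of Theorems 1.1–1.3. The failure is caused by a Hopf bifurcation, in which the service completions of different queues partially synchronize. Rybko et al. [12] found collective oscillations in a different family of networks, with several job classes. The parameters in Theorem 1.4 are extreme, and we do not decide whether (1.1) holds for small $D$, such as $D=2$.

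Section 2 introduces the mean-field process and the equilibrium environment. Section 3 derives recursive bounds that hold whether or not this process converges. Sections 4–6 deduce Theorems 1.1–1.3 from them, in each case treating the lower bound first. Section 7 establishes the bifurcation, and Section 8 transfers it to the networks to prove Theorem 1.4.

**Notation.** $C$ and $c'$ denote positive constants that may change from line to line. The *level* of a queue is its number of jobs, including the one in service. A *start* is the beginning of a service, and its level is that of the queue at that moment. $S$ has distribution $F$, and $\xi,\xi_1,\xi_2,\dots$ have density $\bar F$. All auxiliary variables are independent.

## 2. The mean-field process and the equilibrium environment

In this section, $F$ may have an atom at $0$. For a nonincreasing sequence $s=(s_j)$, set
$$\Lambda_j(s)=\alpha\sum_{i=0}^{D-1}s_j^i\,s_{j+1}^{D-1-i}.$$
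The map $\Lambda$ is increasing, homogeneous of degree $D-1$, and Lipschitz in $\|\cdot\|_\infty$ on sequences with values in $[0,1]$. Also,
$$\alpha s_j^{D-1}\le\Lambda_j(s)\le\alpha Ds_j^{D-1},\qquad \Lambda_j(s)(s_j-s_{j+1})=\alpha(s_j^D-s_{j+1}^D).\tag{2.1}$$

A *queue with rates* $\lambda_j(t)\le 2D$ is a FIFO queue whose arrival rate at time $t$ and level $j$ is $\lambda_j(t)$. Its state is the list of remaining service times of its jobs, and $Z(t)$ is its level. We construct it from a Poisson process of *points* (time, height, size) on $\mathbb R\times[0,2D]\times[0,\infty)$, with intensity $dt\,dh\,dF$. A point is accepted as a job if its height is at most the current rate. Two queues with the same initial state and points, and with rates $\lambda,\lambda'$, satisfy
$$\mathbb P(\text{they differ by time }t)\le\int_0^t\|\lambda(r)-\lambda'(r)\|_\infty\,dr.\tag{2.2}$$
By (2.2) and Picard iteration, for each initial law $\mu$ there is a unique queue with rates $\Lambda(s^\mu(t))$, where $s_k^\mu(t)=\mathbb P(Z(t)\ge k)$. We call it the *mean-field process*. An *equilibrium environment* is a law $\mu$ for which this process is stationary; this agrees with the definition in [8].

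In the network, let $s^N_k(t)$ be the fraction of queues with at least $k$ jobs. A queue at level $j$ receives jobs at rate $\Lambda_j(s^N(t))+O(1/N)$, the error being due to sampling without replacement. This rate is nonincreasing in $j$, is at most $\alpha D(s_j^N)^{D-1}$, and averages to $\alpha$ over the queues. We construct the network by giving each queue its own independent points.

The next lemma is proved by the standard coupling for propagation of chaos [13]. Its uniformity in $F$ will be needed in Section 8.

**Lemma 2.1.** *Suppose the initial states of the $N$ queues are independent, with average law $\mu$. For $\varepsilon,T>0$, there are $\delta>0$ and $N_0$, depending only on $\varepsilon,T,D$, such that for $N\ge N_0$,*
$$\mathbb P\Big(\int_0^T\|s^N-s^\mu\|_\infty\,dt+\|s^N(T)-s^\mu(T)\|_\infty>\varepsilon\Big)\le e^{-\delta N}.$$
*The same holds if the rates in both systems are multiplied by deterministic factors in $[0,2]$ that depend on time and level.*

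*Proof.* Pair each queue with a copy having the same initial state and points, but rates $\Lambda(s^\mu)$. The copies are independent. Let $e(t)$ be the $\|\cdot\|_\infty$ distance from their empirical tail to its mean $s^\mu(t)$. Monotonicity in $k$ and Chebyshev's inequality give $\mathbb Ee(t)\to0$, uniformly in all the data. By the bounded differences inequality, for each $\eta>0$ we have $\int_0^Te+e(T)\le\eta$ outside an event of exponentially small probability.

Let $\Delta(t)$ be the fraction of pairs that have differed by time $t$. The counting process $N\Delta$ has intensity at most $CN(\Delta+e+1/N)$. Its exponential martingale shows that, with probability at least $1-e^{-\eta N}$,
$$\Delta(t)\le\eta+2C\int_0^t(\Delta+e+1/N)\quad\text{for all }t.$$
Apply Gronwall's inequality and take $\eta$ small. ∎

For a positive nonincreasing sequence $x$, set
$$\tau_{j,k}(x)=\sum_{i=j}^{k-1}E_i/\Lambda_i(x),$$
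with $\tau_{j,k}=0$ for $j\ge k$. This is the passage time from $j$ to $k$ of a pure birth chain. It decreases in $x$, and
$$\tau_{j,k}(Mx)=M^{1-D}\tau_{j,k}(x).\tag{2.3}$$

The recursion in the next proof is that of [1], where uniqueness was shown for $D=2$.

**Proposition 2.1.** *For all $D$, $\alpha$ and mean-one $F$, there is exactly one equilibrium environment. Its tail $P^*$ has $P_1^*=\alpha$ and $P_k^*>0$, and each $P_k^*$ is continuous in $(\alpha,F)$ for the weak topology.*

*Proof.* In an equilibrium environment with tail $P$, starts occur at rate $\alpha$, so $P_1=\alpha$. By (2.1) and the balance of level crossings, the level $I$ of a typical start has $\mathbb P(I\ge j)=P_j^D$ for $j\ge2$. With $r_j(t)=\mathbb P(\tau_{I,j}(P)\le t)$, we therefore have
$$P_j=\alpha\,\mathbb Er_j(\xi).\tag{2.4}$$
The function $r_j$ depends only on $P_1,\dots,P_j$. Moreover $r_{j+1}(0)=P_{j+1}^D$ and $r_{j+1}'=\Lambda_j(P)(r_j-r_{j+1})$. Integrating against $\bar F$, and using (2.4) for $j$, gives
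$$\mathbb Er_{j+1}(S)-P_j^D=\alpha^{-1}\Lambda_j(P)\big(P_{j+1}-\alpha\mathbb Er_{j+1}(\xi)\big).\tag{2.5}$$

Regard $P_{j+1}\in[0,P_j]$ as a variable. The left side of (2.5) is continuous and strictly increasing in it, and is positive at $P_j$. The right side is negative at $0$. Hence (2.4) for $j+1$ has exactly one solution, which lies in $(0,P_j)$ and is continuous in the data. This proves uniqueness and continuity.

For existence, take the sequence so constructed. Its limit satisfies $P_\infty=\alpha P_\infty^D$ by (2.4), and so is $0$. The vanishing of (2.5) says that the law of $I$ is stationary for the levels of successive starts of the queue with rates $\Lambda(P)$. A service is followed by an idle period with probability $1-\alpha^D$, so the mean time between starts is $1+(1-\alpha^D)/\Lambda_0(P)=1/\alpha$. By (2.4), the stationary tail of this queue is $P$. ∎

## 3. Recursive bounds without the ansatz

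In Sections 3–6, the service times of the jobs initially waiting are i.i.d. with law $F$, and are independent of $(Z,R)$, where $R$ is the residual service time. A family $\mathcal K$ of initial laws is *tight* if the laws of $(Z,R)$ are. Since $s^\mu(t)$ need not converge, we work with the envelopes
$$u_k=\sup_{\mathcal K}\limsup_{t\to\infty}\sup_{\mu\in\mathcal K}s_k^\mu(t),\qquad l_k=\inf_{\mathcal K}\liminf_{t\to\infty}\inf_{\mu\in\mathcal K}s_k^\mu(t),$$
taken over tight families. A statement holds *eventually* if, for each tight $\mathcal K$, it holds for all $\mu\in\mathcal K$ and all $t\ge t(\mathcal K)$.

**Proposition 3.1.** *For each of the three meanings of $P_k$, $l_k\le P_k\le u_k$. Moreover, $u_k\to0$.*

**Proposition 3.2.** *There is a nonincreasing function $H_-$, positive near $0$, such that*
$$l_k\ge\mathbb EH_-(\tau_{1,k}(l))>0\quad\text{for }k\ge1.\tag{3.1}$$
*For each $\varepsilon>0$, there is $T$ with $H_-(t)\ge(\alpha-\varepsilon)\bar F_I(t+T)$ for all $t$.*

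**Proposition 3.3.** *Suppose $\bar F_I\le(1+o(1))h$, with $h$ regularly varying of index $-b\le0$. For each $\varepsilon>0$, there are $K$ and a bounded nonincreasing function $H_+$, with $\limsup_{t\to\infty}H_+(t)/h(t)\le\alpha+\varepsilon$, such that*
$$u_k\le\mathbb EH_+(\tau_{K,k}(u))\quad\text{for }k>K.\tag{3.2}$$

As in [8], the lower bound comes from queues that build up during a single service time. Proposition 3.3 shows that other ways of building up do not affect even the leading constant.

### Demonstration of Proposition 3.1

The expected number of starts in a unit interval is at most a constant $C_1$, given by the renewal function of $F$. Therefore
$$\mathbb P(R(t)>m)\le\mathbb P(R(0)>t+m)+C_1\sum_{j\ge0}\bar F(m+j).\tag{3.3}$$
Let $Y$ be the number of services that would be completed in $(t,t+T]$ if the queue never ran out of jobs, and set $\varepsilon(t,T)=\mathbb E|Y/T-1|$. By (3.3) and the renewal theorem, $\varepsilon(t,T)\to0$ as $T\to\infty$, uniformly in $t\ge0$ over each tight family. There are also numbers $\varepsilon_T\to0$, depending only on $F$, with $\varepsilon(t,T)\le\varepsilon_T$ eventually. This last bound holds as well for a queue of any network in equilibrium.

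For $L\ge2K$, let $\psi$ be the continuous function that equals $\psi_\infty(z)=(z/K)\wedge2$ on $[0,L]$, then decreases with slope $-1/K$ until it reaches $0$, and then stays at $0$. Set $\varphi(z)=\int_0^z\psi$.

**Lemma 3.1.** *For the mean-field process, and for a queue of a network in equilibrium,*
$$\mathbb E\big[\varphi(Z(t+T))-\varphi(Z(t))\big]\le T\Big(-(1-\alpha)\mathbb E\psi_\infty(Z(t))+2\mathbb P(Z(t)>L)+2\varepsilon(t,T)+\frac{C_T}K\Big).\tag{3.4}$$

*Proof.* Let $A$ be the number of arrivals in $(t,t+T]$. The second moments of $A$ and $Y$ are at most $C_T$. The number of departures equals $Y$ unless $Z(t)\le Y+1$, in which case $\psi(Z(t))\le(Y+1)/K$. Since $\psi$ is $1/K$-Lipschitz, the left side of (3.4) is at most $\mathbb E[\psi(Z(t))(A-Y)]+C_T/K$. Clearly
$$\mathbb E[\psi(Z(t))Y]\ge T\big(\mathbb E\psi_\infty(Z(t))-2\mathbb P(Z(t)>L)-2\varepsilon(t,T)\big).$$
The arrival rate decreases in the level and has average $\alpha$, while $\psi_\infty$ increases. Chebyshev's integral inequality gives $\mathbb E[\psi_\infty(Z(r))\lambda_{Z(r)}(r)]\le\alpha\mathbb E\psi_\infty(Z(r))$. (In the network, apply it to the empirical average and use exchangeability.) Integrating over $r\in(t,t+T]$ yields
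$$\mathbb E[\psi(Z(t))A]\le\alpha T\,\mathbb E\psi_\infty(Z(t))+C_T/K.\qquad∎$$

Call a start *low* if its level is at most $K$. Given constants $\bar\lambda_j\le\rho\le1/2$, $j\ge K$, let $\bar Z$ be the queue with these rates that begins with a start at level $K$. Kill it at the first departure that leaves at most $K$ jobs. Let $g_k(r)$ be the probability that it is alive at time $r$ with $\bar Z(r)\ge k$. For the mean-field process, let $\mathcal B_t(dr)$ be the expected number of starts in $t-dr$.

**Lemma 3.2.** *Suppose the mean-field rates at levels $j\ge K$ are at most $\bar\lambda_j$ during $[t_0,t]$. Then, for $k>K$,*
$$s_k(t)\le\int_{[0,t-t_0)}g_k\,d\mathcal B_t+\pi(t).\tag{3.5}$$
*The integral is at most $\omega(k-K)$, where $\omega$ depends only on $F$ and tends to $0$. The term $\pi(t)$ is at most the probability that $Z(t_0)$, plus the number of points in $(t_0,t_0+R(t_0)]$, exceeds $K$. It tends to $0$ as $t\to\infty$, uniformly over tight families.*

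*Proof.* At each low start, launch a copy of $\bar Z$ that uses the same arrival times and heights, and the same successive service times, as $Z$. The two queues have the same departure times while both are busy, so $Z\le\bar Z$ until $Z$ empties or $\bar Z$ is killed. In either case, $Z$ makes a new low start before it exceeds $K$. Decomposing by the last low start gives (3.5), with $\pi(t)$ the probability that $Z(t)\ge k$ and there is no low start in $(t_0,t]$.

The first bound on $\pi$ is immediate. The second follows by comparison with an M/G/1 queue with arrival rate $1/2$. Finally, let $\zeta$ be the length of a busy period of that queue and $M$ its maximal level. Since $\mathbb E\zeta=2$, we may take $\omega(i)=C_1\mathbb E[\zeta+1;M\ge i]$. ∎

*Proof of Proposition 3.1.* For a network in equilibrium, the left side of (3.4) is $0$. Letting $L\to\infty$ gives $(1-\alpha)P_K^{(N)}\le2\varepsilon_T+C_T/K$. With (3.3), this shows that the equilibrium marginals are tight in $N$, as is known from [5].

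By Markov's inequality, the empirical law of $(Z,R)$ lies in a fixed tight family with probability at least $1-\eta$, for all $N$. Condition on the initial values of $(Z,R)$ and apply Lemma 2.1 with $T$ large. This gives $l_k-\eta\le s_k^N(T)\le u_k+\eta$ with probability at least $1-2\eta$, for large $N$. Stationarity yields the bounds on the limit points of $P_k^{(N)}$. The bounds on $P_k^*$ are trivial.

To show $u_k\to0$, fix $\theta\in(0,1)$ with $\alpha D\theta^{D-1}\le1/2$. Take $L=2K$ and $V(t)=\mathbb E\varphi(Z(t))/2K$. Then
$$V\le\mathbb E\psi_\infty(Z),\qquad s_K\le4V,\qquad s_{\lceil K/2\rceil}\le16V,$$
and (3.4) gives
$$V(t+T)\le V(t)+\frac T{2K}\Big(-(1-\alpha)V(t)+2s_{2K}(t)+2\varepsilon(t,T)+\frac{C_T}K\Big).\tag{3.6}$$

First fix a tight family. Choose $T$ and then $K$ large, depending on the family, so that in particular $V(0)\le\theta/8$. As long as $V\le\theta/4$, we have $s_K\le\theta$, and Lemma 3.2 with $t_0=0$ shows that $s_{2K}$ is as small as we wish. So (3.6) preserves $V\le\theta/8$ at multiples of $T$. In between, $V$ changes by at most $C_T/K$. Hence $s_K\le\theta$ at all times.

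Next suppose only that $s_K\le\theta$ from some time on, uniformly over the family. Lemma 3.2 and (3.6) give, with the same uniformity,
$$\limsup_{t\to\infty}V(t)\le\big(2\omega(K)+2\varepsilon_T+C_T/K\big)/(1-\alpha).$$
For suitable $T$, this is less than $\theta/16$ whenever $K\ge K_0$, where $K_0$ does not depend on the family. So $s_{\lceil K/2\rceil}\le\theta$ from some later time on. After finitely many halvings, $s_{K_0}\le\theta$ eventually. Lemma 3.2 now gives $u_k\le\omega(k-K_0)$. ∎

We record a consequence. In an interval of length $T$, the expected number of arrivals is $\alpha T$. The numbers of starts and arrivals differ by the change in $(Z-1)^+$, and both have second moment $O(T^2)$. Since $u_k\to0$, for each $\varepsilon>0$ there is $T$ such that, eventually,
$$(\alpha-\varepsilon)T\le\mathcal B_t[0,T)\le(\alpha+\varepsilon)T.\tag{3.7}$$

### Demonstration of Propositions 3.2 and 3.3

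*Proof of Proposition 3.2.* Set
$$H_-(x)=\sup_{M<\infty}\ \inf_{\mathcal K}\liminf_{t\to\infty}\inf_{\mu\in\mathcal K}\int_{[x,M]}\bar F\,d\mathcal B_t .$$
By (3.7), $H_-(x)\ge(\alpha-\varepsilon)T\sum_{i\ge1}\bar F(x+iT)\ge(\alpha-\varepsilon)\bar F_I(x+T)$.

By (3.3) and $u_k\to0$, the workload is eventually below a fixed constant with probability at least $1/2$. An interval of that length contains no points with positive probability. So the probability of being empty is eventually bounded below. An empty queue receives jobs at rate at least $\alpha$, and hence $H_-(x)>0$ whenever $\bar F(2x)>0$.

A service that started at time $t-r$ is still in progress at $t$ with probability $\bar F(r)$. During it, the level is a birth chain started at $1$ or higher. Eventually, the rates of this chain at levels $j<k$ are at least $(1-\eta)\Lambda_j(l)$. Thus $s_k(t)\ge\mathbb E\int_{[\tau,M]}\bar F\,d\mathcal B_t$, with $\tau=\tau_{1,k}(l)/(1-\eta)$. Fatou's lemma, followed by $M\to\infty$ and $\eta\to0$, gives (3.1). Positivity follows by induction from (2.1). ∎

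*Proof of Proposition 3.3.* Fix $T$ as in (3.7). Take $K$ so large that $\rho=2\alpha Du_K^{D-1}$ is small. Since $u_j\to0$, Lemma 3.2 applies for large $t_0$ with $\bar\lambda_j=\Lambda_j(u)+\eta\le\rho$, for any small $\eta>0$.

Let $N_k$ be the expected number of jumps of $\bar Z$ from $k-1$ to $k$. The total variation of $g_k$ is at most $2N_k$. Splitting the integral in (3.5) into intervals of length $T$ gives
$$u_k\le(\alpha+\varepsilon)\Big(\int_0^\infty g_k+2TN_k\Big).\tag{3.8}$$

Let $m_j$ be the expected number of starts of $\bar Z$ at level $j$, and $v_j$ its expected time at level $j$. Both are finite measures in $j$. Let $G$ be the transition kernel of the birth chain with rates $\bar\lambda$, run for time $\xi$. Then $v=mG$.

For $j>K$, the starts at levels $\ge j$ are as numerous as the arrivals that find at least $j$ jobs. So $m[j,\infty)\le\rho\,v[j,\infty)$. Counting the initial start as well, we obtain
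$$m\preceq\delta_K+\rho\,mG,$$
where $\preceq$ compares all tail sums. The kernel $G$ is stochastically monotone, so iteration gives $m\preceq\sum_{n\ge0}\rho^n\delta_KG^n$. With $\tau$ the passage time of the birth chain from $K$ to $k$, it follows that
$$\int_0^\infty g_k\le\sum_{n\ge1}\rho^{n-1}\mathbb P(\tau\le\xi_1+\dots+\xi_n),\qquad N_k\le\sum_{n\ge0}\rho^n\mathbb P(\tau\le S+\xi_1+\dots+\xi_n).$$
Letting $\eta\to0$, we obtain (3.2) with
$$H_+(t)=(\alpha+\varepsilon)\sum_{n\ge0}\rho^n\Big(\mathbb P(\xi_1+\dots+\xi_{n+1}\ge t)+2T\,\mathbb P(S+\xi_1+\dots+\xi_n\ge t)\Big).$$

We have $\mathbb P(S\ge t)\le2\bar F_I(t/2)/t=o(h(t))$. Potter's bounds [4, Theorem 1.5.6] give $\bar F_I(t/n)\le Cn^{b+1}h(t)$ for large $t$ and all $n$. A union bound now shows that $\limsup H_+/h\le(\alpha+\varepsilon)(1+CT\rho)$. Since $\rho$ is chosen after $T$, the proposition follows. ∎

## 4. The case where $\beta>D/(D-1)$

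*Proof of Theorem 1.1.* Let $b=m+\theta>1/(D-1)$ be nonintegral, with $m=\lfloor b\rfloor$. Let $\gamma(b)$ be the root of (1.3), and set
$$(\mathcal Ly)_k=(D-1)(y_{k-1}+\dots+y_{k-m}+\theta y_{k-m-1}).$$
The coefficients of $\mathcal L$ are positive and sum to more than $1$, and $\mathcal L$ fixes the sequence $\gamma(b)^k$.

For the lower bound, take $b>\beta-1$, so that $H_-(t)\ge c't^{-b}$ for $t\ge1$. Put $\lambda_j=\Lambda_j(l)$ and $t=k/\lambda_{k-m-1}$. Requiring each summand of $\tau_{1,k}$ to be at most $t/k$, as in [8], gives
$$l_k\ge c'2^{-k}k^{-b}\lambda_{k-1}\cdots\lambda_{k-m}\lambda_{k-m-1}^\theta .$$
By (2.1), $y_k=\log(1/l_k)$ satisfies $y_k\le(\mathcal Ly)_k+Ck$. For large $C'$, the sequence $y'_k=y_k+C'k$ satisfies $y'\le\mathcal Ly'$ from some index on. So $y_k\le C\gamma(b)^k$.

For the upper bound, take $b<\beta-1$, so that $H_+(t)\le Ct^{-b}$. With $\lambda_j=\Lambda_j(u)$,
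$$\mathbb P(\tau_{K,k}\le t)\le\lambda_{k-1}\cdots\lambda_{k-m}\,t^m\,(\lambda_{k-m-1}t\wedge1).$$
Integrating against $t^{-b-1}$ gives $u_k\le C\lambda_{k-1}\cdots\lambda_{k-m}\lambda_{k-m-1}^\theta$. So $x_k=\log(1/u_k)$ satisfies $x\ge\mathcal Lx-C$. For large $C'$, $x'=x-C'$ satisfies $x'\ge\mathcal Lx'$, and it is positive from some index on because $u_k\to0$. So $x_k\ge c'\gamma(b)^k$ for large $k$.

The root of (1.3) is continuous in $b$ and tends to $D$ as $b\to\infty$. Letting $b\to\beta-1$ proves everything except the lower bound on $P_k$ when $\beta=\infty$. There, use a fixed $t>0$ with $H_-(t)>0$ to get $l_k\ge c'\prod_{j<k}(c'l_j^{D-1}/k)$. Then $y_k\le(D-1)\sum_{j<k}y_j+Ck^2$, and so $y_k\le CD^k$. ∎

## 5. The case where $\beta\in[1,D/(D-1))$

Let $h$ be regularly varying with index $-b\le0$, where $a=(D-1)b<1$. Define $t_k$ by $D\alpha^Dt_kh(t_k)^{D-1}\sim(1-a)k$, and let $p_k\sim\alpha h(t_k)$. We take $h$ and $p$ nonincreasing. The sequences $t_k$ and $p_k$ are regularly varying, with indices $1/(1-a)$ and $-b/(1-a)$.

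**Proposition 5.1.** *If $\bar F_I\ge(1+o(1))h$, then $\liminf l_k/p_k\ge1$. If $\bar F_I\le(1+o(1))h$, then $\limsup u_k/p_k\le1$.*

Part (b) of Theorem 1.2 follows with $h=\bar F_I$. Part (a) follows with $h(t)=t^{1-\beta\pm\varepsilon}$.

*Proof.* We have $\Lambda_j(p)\sim\alpha Dp_j^{D-1}\sim(1-a)j/t_j$. By Karamata's theorem, for fixed $K$, $\tau_{K,k}(p)$ has mean asymptotic to $t_k$ and variance $O(t_k^2/k)$. Thus
$$\tau_{K,k}(p)/t_k\to1\quad\text{in probability}.\tag{5.1}$$
Keeping only the summands with $j\ge k/2$ shows that each negative moment of this ratio is bounded for large $k$. Fix $b'>b$ with $a'=(D-1)b'<1$.

For the lower bound, let $m_k=1\wedge\min_{1\le j\le k}l_j/p_j$. By (2.3), (3.1), (5.1) and Potter's bounds, for large $k$,
$$l_k\ge\tfrac12H_-(2m_k^{1-D}t_k)\ge c'm_k^{a'}p_k .$$
Whenever the minimum defining $m_k$ is attained at $k$, this gives $m_k^{1-a'}\ge c'$. So $m=\liminf l_k/p_k>0$. For $0<m'<m$, we have $l_j\ge m'p_j$ for all large $j$, and the finitely many other summands of $\tau_{1,k}(l)$ are negligible compared with $t_k$. Hence (3.1) and (5.1) give $m\ge(m')^a$. Therefore $m\ge1$.

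For the upper bound, let $M_k=1\vee\max_{K\le j\le k}u_j/p_j$. Potter's bounds give
$$H_+(t)\le Cp_k\big(1\vee(t_k/t)^{b'}\big)\quad\text{for all }t>0.$$
By (2.3) and (3.2), $u_k\le CM_k^{a'}p_k$ for large $k$, and so $M=\limsup u_k/p_k<\infty$. For $M'>M$, (3.2), (5.1) and uniform integrability give $M\le(1+\varepsilon/\alpha)(M')^a$. Letting $M'\downarrow M$ and $\varepsilon\downarrow0$ gives $M\le1$. ∎

## 6. The case where $\beta=D/(D-1)$

*Proof of Theorem 1.3.* Set $b=1/(D-1)$. Each coefficient in $W(r)$ is strictly increasing in $r$, and $W(r)$ increases from $0$ to $\infty$. A sum of two or more exponential variables has a finite moment of order $-b$. So $\mathbb EW(r)^{-b}$ decreases continuously and strictly from $\infty$ to $0$, which gives the claims about $r(c)$.

Let $W_n(r)$ be the sum of the first $n$ terms of $W(r)$. For the geometric sequence $x_j=xr^{j-k}$, $\tau_{K,k}$ has the law of $x^{1-D}W_{k-K}(r)$.

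For the lower bound, let $r<r(c_1)$, and suppose that $\inf_kl_k/r^k=0$. Then there are infinitely many $k$ with $l_j\ge l_kr^{j-k}$ for all $1\le j\le k$. For these $k$, (3.1) gives
$$1\ge l_k^{-1}\,\mathbb EH_-\big(l_k^{1-D}W(r)\big).$$
We have $l_k\to0$ and $\liminf t^bH_-(t)\ge\alpha c_1(D-1)$. By Fatou's lemma, $1\ge\alpha c_1(D-1)\mathbb EW(r)^{-b}$, which contradicts $r<r(c_1)$. So $l_k\ge c'r^k$.

For the upper bound, let $r\in(r(c_2),1)$, and suppose that $\sup_ku_k/r^k=\infty$. Then there are infinitely many $k$ with $u_j\le u_kr^{j-k}$ for all $j\le k$. For these $k$, (3.2) with $h(t)=c_2(D-1)t^{-b}$ gives
$$1\le u_k^{-1}\,\mathbb EH_+\big(u_k^{1-D}W_{k-K}(r)\big).$$
Since $H_+(t)\le Ct^{-b}$ and $u_k\to0$, dominated convergence yields $1\le(\alpha+\varepsilon)c_2(D-1)\mathbb EW(r)^{-b}$. This is false for small $\varepsilon$. So $u_k\le Cr^k$. ∎

For $D=2$, $W(r)$ has the law of $rI/(\alpha(1+r))$, where $I=\sum_{i\ge0}r^iE_i$. This is the exponential functional studied in [3]. Writing $I=E_0+rI'$ and integrating by parts in $E_0$ gives $\mathbb E[1/I]=\mathbb E\log I-\mathbb E\log(rI')=\log(1/r)$, and hence (1.5).

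## 7. A Hopf bifurcation for the mean-field process

We now turn to Theorem 1.4. The auxiliary notation of Sections 3–6 is no longer in force. Set $q=e^{-250}$ and $p=1-q$. In Sections 7 and 8 we rescale time so that the mean service time is $q$. Thus $\Lambda$ and the range of heights are divided by $q$. In this section, the service distribution is
$$F_0=p\delta_0+q\delta_1 .$$

Fix $K\ge2$ with $p^{K-1}\le1/2$. For a parameter $\sigma>0$, set
$$f=1-e^{-\sigma},\qquad c=p^{K-1}(1-qf),\qquad\kappa=\frac c{1-c},\qquad\alpha=(1-c)^{1/D},$$
$$A=\Big(\kappa+\log\frac{1-c}{qf}\Big)\frac{\sigma^2e^{-\sigma}}{f(1-qf)},\qquad\Theta=\frac A{4\pi^2(1+\kappa/2)} .$$
As $\sigma\to0$, $\Theta\to0$. At $\sigma=1$, we have $A\ge249/(e-1)$ and $\kappa\le1$, so $\Theta>2$. We can therefore fix an interval $[\sigma_-,\sigma_+]\subset(0,1)$ on which $\Theta\le2$, with $\Theta(\sigma_-)=1/2$ and $\Theta(\sigma_+)=2$. All asymptotics below are as $D\to\infty$, with $q$ and $K$ fixed, uniformly on this interval.

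The following picture is not used in the proofs, but explains them. After a completion, a queue loses its leading jobs of size zero. It is refilled to level $K$ in a time of order $\log(1/q)/D$, and only then competes for a further job. Queues that complete just before a cluster of other completions are being refilled when such jobs are easiest to obtain. They therefore go idle more often, which delays them into the cluster. For small $q$, this effect outweighs the spreading caused by the randomness of idle times.

### The time-one map

Let $\ell$ be the space of row vectors $(x_j)_{j\ge1}$ with norm $\sum_j2^j|x_j|$. Let $n_j=s_j-s_{j+1}$, and let $b_j(t)$ and $d_j(t)$ be the rates at which unit services start and end at level $j$. Let $Q(t)$ be the generator of the birth chain with rates $\lambda_j(t)$, $j\ge1$, and $U(r,t)$ its transition matrices.

A completion at level $i$ is followed at once by a unit start at level $j$ with probability $R_{ij}=qp^{i-j-1}$, $1\le j<i$. With the remaining probability $p^{i-1}$, the queue empties. The matrix $R$ has norm at most $1/2$ on $\ell$. We have
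$$d(t)=b(t-1)U(t-1,t),\qquad b=dR+q\lambda_0(1-s_1)e_1,\qquad n(t)=\int_{t-1}^tb(r)U(r,t)\,dr.\tag{7.1}$$
For the mean-field process, $\lambda=\Lambda(s)$, and so $q\lambda_0(1-s_1)=\alpha(1-s_1^D)$.

As the state, we take the density of the residual service time at each level. This is an element $x$ of $X=L^1([0,1];\ell)$; at time $t$, it is $x(r)=b(t+r-1)U(t+r-1,t)$. From a state $x$ at time $0$, the evolution on $[0,1]$ is given by $d(t)=x(t)U(0,t)$, the equation for $b$ in (7.1), and $n'=nQ+b-d$. The state at time $1$ is $b(r)U(r,1)$.

Denote this state by $\Psi(x,\lambda)$ when the rates $\lambda\in L^1([0,1];\ell^\infty)$ are prescribed, and by $\Phi_h(x)$ when $\lambda=\Lambda(s)+h$. Write $\Phi=\Phi_0$. The equations for $(n,U)$ are differential equations in a Banach space, with polynomial right sides and integrable coefficients. So these maps are analytic near the equilibrium state $x^*$, jointly in all arguments and in $\sigma$. A star will always indicate equilibrium values. The map $\Psi(\cdot,\lambda^*)$ is affine, and we denote its linear part by $\mathsf P$.

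The goal of this section is the following result.

**Proposition 7.1.** *There is $\theta_0<1$ such that, for each large $D$, the following hold for some $\sigma$.*

*(a) $\mathsf P$ has spectral radius less than $1$.*

*(b) There is a bounded open neighborhood $\mathcal U$ of $x^*$, with $\Phi(\mathcal U)\subset\mathcal U$, on which $\Phi_h$ is uniformly Lipschitz for small $h$. Solutions started in $\mathcal U$, with $h$ small, have $s_{K+1}\le\theta_0$ on $[0,1]$. There is also a set $\mathcal T\subset\mathcal U$ with*
$$\operatorname{dist}(x^*,\mathcal T)>0,\qquad\operatorname{dist}(\Phi(\mathcal T),X\setminus\mathcal T)>0 .$$

*(c) There is a bounded function $g_j(t)$ with the following property for all small $\varepsilon>0$. Start the mean-field process at $x^*$, and multiply its rates by $1+\varepsilon g_j(t)$ during $[0,1]$. Then its states at integer times stay in $\mathcal U$ and enter $\mathcal T$.*

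### The equilibrium

Set $B=\sum_jb_j$, and let $J_j=\sum_{i\ge j}p^{i-j}d_i$ be the rate at which queues drop below level $j$. For the mean-field process, (7.1) implies
$$s_1'=\alpha(1-s_1^D)-J_1,\qquad s_j'=\frac\alpha q(s_{j-1}^D-s_j^D)-J_j\quad(j\ge2).\tag{7.2}$$
Summation gives the conservation law
$$q\sum_{j\ge2}s_j'=\alpha-B.\tag{7.3}$$

**Lemma 7.1.** *In equilibrium, $s_j^D=1-cp^{1-j}+O(e^{-c'D})$ for $1\le j\le K$, $\lambda_K=\sigma+O(1/D)$, and $s_{K+1}$ is bounded away from $1$. The state $x^*$ belongs to $X$ and is continuous in $\sigma$.*

*Proof.* We have $s_1=B=\alpha$, $J_1=\alpha c$ and $J_j=d_j+pJ_{j+1}$. So $J_j\le\alpha cp^{1-j}$, and (7.2) gives $1-s_j^D\le cp^{1-j}$. In particular, $s_K^D\ge qf$. Hence $\lambda_j\ge c'D$ for $j<K$, and so $d_j$ is exponentially small for $j<K$. For $j\le K$, the preceding inequalities are therefore equalities up to exponentially small errors.

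It follows that
$$d_K=J_K-pJ_{K+1}=\alpha\big(e^{-\sigma}+(p/q)s_{K+1}^D\big)+O(e^{-c'D}).$$
Since $d_K$ is bounded below, $\lambda_K$ is bounded. By the formula for $\Lambda_K$, this forces $s_{K+1}$ to be bounded away from $1$. Then $\sup_{j>K}\lambda_j$ and $\sum_{j>K}b_j=\alpha s_{K+1}^D$ are exponentially small. So $d_K=e^{-\lambda_K}+O(1/D)$, which identifies $\lambda_K$.

Finally, $s_{j+1}\le\sum_{i>j}d_i\le\sum_{i>j}J_i=(\alpha/q)s_j^D$. This uniform tail bound and Proposition 2.1 give the last claim. ∎

**Lemma 7.2.** *For large $D$, $\Phi'(x^*)$ has essential spectral radius less than $1$, and $\mathsf P$ has spectral radius less than $1$.*

*Proof.* Let $\mathsf P_0x(r)=x(r)U^*(0,r)RU^*(r,1)$. Its spectral radius is at most that of $RU^*(0,1)$ on $\ell$. By Lemma 7.1, $U^*(0,1)$ converges in norm to the matrix $U_\infty$ that fixes $e_j$ for $j>K$ and sends $e_j$ to $(1-f)e_K+fe_{K+1}$ for $j\le K$. The span of $e_1,\dots,e_{K+1}$ is invariant under $RU_\infty$, and the row sums there are at most $1-p^K$. On the quotient, the norm is at most $1/2$. So $\mathsf P_0$ has spectral radius less than $1$ for large $D$.

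The differences $\Phi'(x^*)-\mathsf P_0$ and $\mathsf P-\mathsf P_0$ are bounded linear functions of the variations of $s_1$ and of $\lambda$ on $[0,1]$. The variation of each $s_j$ is bounded in $W^{1,1}[0,1]$ by $C\|x\|$, and so is a compact map into $L^1$. For $D\ge3$, the derivatives of $\Lambda_j$ at $s^*$ tend to $0$ as $j\to\infty$. Hence both differences are compact.

An eigenvector of $\mathsf P$ is a signed measure of total mass $0$, once the empty state is included. The queue with rates $\lambda^*$ is ergodic, so the images of this measure tend to $0$ in total variation. Its eigenvalue therefore has modulus less than $1$. ∎

### The equations for large $D$

We use the coordinates
$$v=\big(b,\ y_1,\dots,y_K,\ \lambda,\ (s_j)_{j\ge K+2}\big),\qquad y_j=D(1-s_j).$$
From here through Lemma 7.4, $\lambda$ without an index means $\lambda_K$. The identity $\lambda(s_K-s_{K+1})=(\alpha/q)(s_K^D-s_{K+1}^D)$ determines $s_{K+1}$.

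We write $O_m$ for a functional of the path of $v$ on $[t-1,t]$ that is analytic, and bounded by $CD^{-m}$, on a complex ball of fixed radius about $v^*$ in the supremum norm. We write $O_m'$ if the $C^1$ norm is used, and $O_\infty$ if the bound is exponentially small. By Cauchy's estimates, the Taylor coefficients obey the same bounds.

On a small enough ball, $\operatorname{Re}\lambda_j\ge c'D$ and $|\lambda_j|\le CD$ for $j<K$, and $\lambda_j=O_\infty$ uniformly for $j>K$. The latter fact gives
$$b_j(t)=(b(t-1)R)_j+O_\infty\quad(j>K),\qquad s_j(t)=\int_{t-1}^t\sum_{i\ge j}b_i+O_\infty\quad(j\ge K+2),$$
with errors measured in $\ell$. Since $\|R\|\le1/2$, these coordinates are exponentially small, relative to the others, at each order of the expansions below. We absorb them into the terms $O_\infty$.

The former fact shows that the time taken to climb from level $j<K$ to level $K$ has a (complex) density bounded by $CDe^{-c'Dr}$. For a climb beginning at $t-1$, its mean is $\sum_{i=j}^{K-1}1/\lambda_i(t-1)+O_2'$. Consequently $d_j=O_\infty$ for $j<K$. Writing $J=J_K$, we have $J_j=p^{K-j}J+O_\infty$ for $j\le K$, and $J=pB(t-1)+qd_K+O_\infty$.

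A queue whose climb takes time $r$ is still at level $K$ at time $t$ with probability $\exp(-\int_{t-1+r}^t\lambda)$. Expanding in $r$ gives
$$J(t)=B(t-1)\Big(p+qe^{-\int_{t-1}^t\lambda}\Big)+O_1,\tag{7.4}$$
and, more precisely,
$$J(t)=pB(t-1)+qe^{-\int_{t-1}^t\lambda}\Big(B+\frac{\lambda M}D\Big)(t-1)+O_2',\qquad M=D\sum_{j\le i<K}\frac{b_j}{\lambda_i}.\tag{7.5}$$
Here $M$ is a bounded analytic function of $(b,y)$ that is real for real arguments. In equilibrium, $\lambda_in_i=\sum_{j\le i}b_j+O_\infty$ for $i<K$, and so
$$M^*=y_K^*-y_1^*+O_\infty=\log\frac{1-c}{qf}+O(1/D).$$

The first $K$ equations in (7.2), the equation for $n_K$ in (7.1), and the sum of the equations for $n$ become
$$-\frac{y_1'}D=\alpha(1-s_1^D)-p^{K-1}J+O_\infty,\qquad-\frac{y_j'}D=\frac\alpha q(s_{j-1}^D-s_j^D)-p^{K-j}J+O_\infty,\tag{7.6}$$
$$\frac\alpha qs_K^D=\lambda(t)\int_0^1B(t-r)e^{-\int_{t-r}^t\lambda}\,dr+O_1,\tag{7.7}$$
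$$y_1+D\int_{t-1}^tB=D.\tag{7.8}$$
In these equations, $s_j^D=e^{-y_j}+O_1$ for $j\le K$.

By the *reduced system* we mean (7.6)–(7.8) with their exact remainders, together with the equations of (7.1) for $b_j$, $j\ge2$, and for $n_j$, $j\ge K+2$. For the expansions in exponentials considered below, it is equivalent to (7.1). Indeed, (7.8) and the first equation of (7.6) recover the equation for $b_1$. By (7.6), the defect $m$ in the equations for $n_j$, $j<K$, satisfies $m'=mQ$ on these levels. The eigenvalues of $Q^*$ there are at most $-c'D$, so the defect vanishes order by order. Then (7.8) recovers the equation for $n_{K+1}$.

### The linearized equations

Substituting $v=v^*+\hat ve^{zt}$ and linearizing the reduced system gives an equation $\mathcal M(z)\hat v=0$. For $\operatorname{Re}z\ge0$, $\mathcal M(z)$ is invertible on the coordinates above level $K$ described earlier, and only finitely many other coordinates remain. So it is invertible as soon as it is injective. We call $z$ a *root* if $\mathcal M(z)$ is not injective.

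**Lemma 7.3.** *For each fixed integer $n\ne0$ and large $D$, there is exactly one root $z_n$ near $2\pi in$. It is simple and continuous in $\sigma$, and*
$$z_n=2\pi in\Big(1-\frac\kappa D\Big)+O(D^{-2}),\qquad\operatorname{Re}z_n=\frac{4\pi^2\kappa(1+\kappa/2)}{D^2}\,(\Theta-n^2)+O(D^{-3}).\tag{7.9}$$
*For large $D$, no root other than $z_{\pm1}$ has $\operatorname{Re}z\ge0$.*

*Proof.* Set $G(z)=(1-e^{-z})/z$. Equations (7.4), (7.7), (7.6) and (7.8) give
$$\hat J=(1-qf)e^{-z}\hat B-qe^{-\sigma}G(z)\hat\lambda+O(\|\hat v\|/D),\tag{7.10}$$
$$\widehat{s_K^D}/q=\sigma G(z+\sigma)\hat B+\big[G(\sigma)-G(z+\sigma)+e^{-\sigma}G(z)\big]\hat\lambda+O(\|\hat v\|/D),\tag{7.11}$$
$$(1-c+z/D)\,\hat y_1=p^{K-1}\hat J+O(e^{-c'D}\|\hat v\|),\qquad\hat y_1=-DG(z)\hat B.\tag{7.12}$$
In (7.11), we used $\sigma(G(\sigma)-G(z+\sigma))/z=G(z+\sigma)-e^{-\sigma}G(z)$. These estimates are uniform in $\operatorname{Re}z\ge0$. So is the bound $\|\hat v\|\le C(|\hat B|+|\hat J|+|\hat\lambda|)$, which follows from (7.6) and the equations for $b$.

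For bounded $z$, summing (7.6) gives $\widehat{s_K^D}=-\hat J+O(\|\hat v\|/D)$. Therefore
$$\big[G(\sigma)-G(z+\sigma)\big]\hat\lambda=-\big[(1-qf)e^{-z}/q+\sigma G(z+\sigma)\big]\hat B+O(\|\hat v\|/D).\tag{7.13}$$
The bracket on the left equals $\int_0^1e^{-\sigma r}(1-e^{-zr})\,dr$, which is nonzero for $\operatorname{Re}z\ge0$, $z\neq0$.

*Roots near $0$.* Suppose there are roots $z\to0$ as $D\to\infty$. By (7.12), $\hat B=O(\|\hat v\|/D)$, so we may normalize $\hat\lambda=1$. Then $\hat J=-qe^{-\sigma}+o(1)$, and by (7.12), $D\hat B$ is within $o(1)$ of a positive constant. Also,
$$\sum_{j\ge2}\hat s_j=-\hat n_K+o(1)=\int_0^1re^{-\sigma r}dr+o(1).$$
By (7.3), $Dz$ is within $o(1)$ of a negative constant. So a fixed neighborhood of $0$ contains no root with $\operatorname{Re}z\ge0$.

*Localization of the other roots.* Let $z$ be any other root with $\operatorname{Re}z\ge0$. Then $\|\hat v\|\le C|\hat B|$, by (7.13) for bounded $z$ and by (7.10)–(7.11) for large $z$. Normalize $\hat B=1$. By (7.12), $G(z)=O(1/D)$, and hence $p^{K-1}\hat J=ce^{-z}+O(1/D)$. With $\zeta=z/(z+(1-c)D)$, (7.12) becomes
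$$1=e^{-z}(1-c\zeta)+O(|\zeta|/D).$$
Since $\operatorname{Re}\zeta\ge|\zeta|^2$, we have $|1-c\zeta|^2\le1-c|\zeta|^2$. It follows that $\zeta=O(1/D)$, that is, $z$ is bounded. So $z=2\pi in+O(1/D)$, with $n\ne0$ bounded.

*Roots near $2\pi in$.* On a small fixed disc about $2\pi in$, prescribe $\hat B$ and omit (7.8). By (7.13), the remaining linear equations, with any inhomogeneous terms, have a unique solution, with bounds uniform in $D$. Let $\hat v(z)$ be the solution with $\hat B=1$ and no inhomogeneous terms. The roots in the disc are the zeros of
$$\Delta(z)=DG(z)+\hat y_1(z).$$
Since $\hat y_1$ is analytic and bounded, Rouché's theorem gives a single, simple zero $z_n$. It satisfies $z_n=2\pi in+O(1/D)$ and
$$\Delta'(z_n)=D/(2\pi in)+O(1).\tag{7.14}$$

At $z=z_n$, (7.10) and (7.12) give $\hat J=1-qf+O(1/D)$ and $G(z)=-\kappa/D+O(D^{-2})$. It follows that $\hat d$, $\hat y$, $\hat b$, and hence $\hat M$, are real up to $O(1/D)$. On the other hand, $G(z+\sigma)=f/(z+\sigma)+O(1/D)$, and (7.13) gives
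$$\hat\lambda=-\frac\sigma{qf}\Big(1-qf+\frac\sigma z\Big)+O(1/D).$$
Linearizing the sharper relation (7.5), we obtain
$$\hat J=e^{-z}\Big(p+qe^{-\lambda^*}+\frac{qe^{-\sigma}}D\big[(\kappa+M^*)\hat\lambda+\sigma\hat M\big]\Big)+O(D^{-2}).$$
By the definition of $A$, this says that, for some bounded real number $\rho$,
$$p^{K-1}\hat J=ce^{-z}\Big(1+\frac{\rho-A/z}D\Big)+O(D^{-2}).$$
Substitution in (7.12) gives
$$e^z-1=-\frac{\kappa z}D\Big(1+\frac1D\Big[\rho-\frac Az-\frac z{1-c}\Big]\Big)+O(D^{-3}).$$
This implies the first part of (7.9), and in particular $\operatorname{Re}z=O(D^{-2})$. With $\omega=2\pi n$, it then implies
$$|e^z|^2-1=\frac{2\kappa}{D^2}\Big(A-\frac{\omega^2}{1-c}\Big)+\frac{\kappa^2\omega^2}{D^2}+O(D^{-3}).$$
Since $1/(1-c)=1+\kappa$, this is the second part of (7.9). The last claim of the lemma follows from $\Theta\le2$. ∎

By Lemma 7.2, the spectral subspace of $\Phi'(x^*)$ for $\{|\mu|\ge1\}$ has finite dimension. It is invariant under the linearized evolution in continuous time, and so is spanned by solutions of the form $e^{zt}$ times a polynomial. Each such $z$ is a root, and $\Delta'(z)\ne0$ excludes nonconstant polynomials. Conversely, a root $z$ gives the eigenvalue $e^z$.

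By (7.9), $\operatorname{Re}z_1$ is negative at $\sigma_-$ and positive at $\sigma_+$. Let $\sigma_0$ be its last zero. At $\sigma_0$, $\Phi'(x^*)$ has the two simple eigenvalues $e^{z_{\pm1}}$ on the unit circle, and the rest of its spectrum lies strictly inside. For $\sigma>\sigma_0$, these two eigenvalues lie outside.

### The direction of the bifurcation

We next compute the sign of the cubic coefficient in the usual normal form (see, e.g., [11]).

**Lemma 7.4.** *Let $D$ be large, $\sigma=\sigma_0$ and $z=z_1$. There are $\gamma\in\mathbb C$, with $\operatorname{Re}\gamma<0$, and a smooth map $\mathcal H$ from a neighborhood of $0\in\mathbb C$ to $X$, such that $\mathcal H(0)=x^*$, $\mathcal H'(0)$ maps onto the real critical subspace, and*
$$\Phi(\mathcal H(w))=\mathcal H\big(e^zw(1+\gamma|w|^2)\big)+O(|w|^4).\tag{7.15}$$

*Proof.* We solve the reduced system up to $O(|w|^4)$ by
$$v=v^*+\sum_{1\le i+j\le3}v_{ij}w^i\bar w^j,\qquad w'=zw+\gamma w|w|^2,$$
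with $v_{10}=\hat v(z)$ and $v_{ji}=\bar v_{ij}$. The corresponding state then defines $\mathcal H$, and (7.15) follows from continuous dependence.

Comparing coefficients gives equations for $v_{11}$, $v_{20}$ and $v_{30}$ with the operators $\mathcal M(0)$, $\mathcal M(2z)$ and $\mathcal M(3z)$. These are invertible by Lemma 7.3. The remaining equation has the form
$$\mathcal M(z)v_{21}+\gamma\mathcal M'(z)v_{10}+g_{21}=0.$$
After eliminating all equations except (7.8), the coefficient of $\gamma$ is $\Delta'(z)\ne0$. So it can be solved, with $B_{21}=0$.

It remains to estimate $\gamma$. Equation (7.8) is linear, and the Taylor coefficients of all the other equations are bounded uniformly in $D$.

At order $|w|^2$, (7.3) gives $B_{11}=0$, and (7.8) gives $(y_1)_{11}=0$. Then (7.6) bounds $J_{11}$, and (7.4) bounds $\lambda_{11}$. So $v_{11}=O(1)$.

Both $G(z)$ and $G(2z)$ are $O(1/D)$. So the terms of frequencies $\pm z$ and $\pm2z$ in $\lambda$ enter (7.4) only with a factor $O(1/D)$. Up to such factors, and up to terms involving $v_{11}$, (7.4) and (7.6) reduce to
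$$y_1(t)=-\log\big(1-cB(t-1)\big)=-\log(1-c)+\kappa\,\delta B+\tfrac12\kappa^2(\delta B)^2+\cdots,$$
where $\delta B=B(t-1)-1$. At order $w^2$, (7.8) therefore reads
$$\Delta(2z)B_{20}+\tfrac12\kappa^2=O(1/D),$$
and $v_{20}=B_{20}\hat v(2z)+O(1)$.

Set $\chi=D^2(2z-z_2)$. By (7.9), $\chi$ is bounded and $\operatorname{Re}\chi=-D^2\operatorname{Re}z_2\ge c'$. By (7.14), $\Delta(2z)=\chi(1+O(1/D))/(4\pi iD)$. So
$$B_{20}=-2\pi i\kappa^2D/\chi+O(1).$$

At order $w|w|^2$, the only unbounded part of $g_{21}$ is the quadratic interaction of $v_{20}$ with $v_{01}$. By the same reduction, (7.8) reads
$$\gamma\Delta'(z)+\kappa^2B_{20}=O(1).$$
By (7.14), $\gamma=-4\pi^2\kappa^4/\chi+O(1/D)$, which has negative real part for large $D$. ∎

### Demonstration of Proposition 7.1

Fix a large $D$. Part (a) is in Lemma 7.2.

For (b), first let $\sigma=\sigma_0$. Renorm the stable subspace so that $\Phi'(x^*)$ is a strict contraction on it. Near $x^*$, write $x=\mathcal H(w)+u$, with $u$ in the stable subspace, and set $V(x)=|w|+\|u\|$. We have
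$$\Phi(x)=\Phi(\mathcal H(w))+\Phi'(x^*)u+O(V(x)\|u\|).$$
So (7.15) gives
$$V(\Phi x)\le V(x)-c'(|w|^3+\|u\|)$$
near $x^*$. For each small $r$, the set $\mathcal U=\{V<r\}$ thus satisfies $\sup_{\mathcal U}V\circ\Phi<r$. This inequality persists for $\sigma$ near $\sigma_0$. For small $r$, the other properties of $\mathcal U$ follow from analyticity and Lemma 7.1.

Now take $\sigma>\sigma_0$ close to $\sigma_0$. Let $(w,u)$ denote instead the linear spectral coordinates of $x-x^*$ for this $\sigma$, and let $(w^+,u^+)$ be those of $\Phi x$. Then
$$w^+=\mu w+O(|w|^2+\|u\|^2),\qquad\|u^+\|\le\theta_1\|u\|+O(|w|^2+\|u\|^2),$$
with $|\mu|>1$. The number $\theta_1<1$ and the implied constants are uniform in $\sigma$ near $\sigma_0$.

If $r$ was chosen small, then on $\mathcal C=\{x\in\mathcal U:\|u\|\le|w|\}$ we have $|w^+|\ge|w|/2$ and $\|u^+\|\le\theta_2|w^+|$, with $\theta_2<1$. There are also $\mu_1>1$ and $r_1>0$ such that $|w^+|\ge\mu_1|w|$ on $\mathcal C\cap\{|w|\le3r_1\}$. Hence $\mathcal T=\mathcal C\cap\{|w|\ge r_1\}$ satisfies (b), and every orbit started in $\mathcal C\setminus\{x^*\}$ enters $\mathcal T$.

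For (c), let $\Gamma=\partial_\lambda\Psi(x^*,\lambda^*)$. The range of $\Phi'(x^*)-\mathsf P$ lies in the range of $\Gamma$. If the functional $w$ vanished on the latter, we would have $w\circ\mathsf P=\mu w$, contrary to (a). The derivative of $\Phi_h(x^*)$ in $h$ has the same range as $\Gamma$, since any prescribed rates $\lambda$ are obtained by taking $h=\lambda-\Lambda(s)$. So some $h$ produces a linear response with $w\ne0$.

This response depends continuously on $(n_j^*h_j)_{j\ge0}$ in the weighted $L^1$ norm. We may therefore take $h$ bounded and supported on finitely many levels. Set $g_j=h_j/\lambda_j^*$. After a fixed number of steps, the linear response satisfies $\|u\|<|w|$. So for all small $\varepsilon$, the perturbed orbit stays in $\mathcal U$ and enters $\mathcal C\setminus\{x^*\}$. ∎

## 8. Failure of asymptotic independence

Instability of $x^*$ does not by itself contradict (1.1), since the network might leave $x^*$ only briefly. Following the Freidlin–Wentzell approach to invariant measures [10], we show that entering $\mathcal T$ is far less costly than leaving it.

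Fix $\theta\in(\theta_0,1)$ and set $\vartheta=2D\theta^{D-1}/q$. Take $D$ large enough for Proposition 7.1 and for $\vartheta(q+2K+2)\le1/4$, and take $\alpha$ from that proposition. Suppose that Theorem 1.4 fails for these values. Then there are distributions $F_n\to F_0$, each of mean $q$, such that for each $n$ the covariances in the theorem tend to $0$ along some sequence of values of $N$. From now on, $N$ is restricted to that sequence. Since their means equal that of $F_0$, the $F_n$ are uniformly integrable.

Fix $n$. By exchangeability, $\operatorname{Var}s_k^N\to0$. By the tightness shown in Section 3, we may assume that $s^N$ converges in probability to a constant tail $P$. By (2.2), a given queue then agrees with high probability, over any bounded time interval, with a queue having the constant rates $\Lambda(P)$. The latter is ergodic, uniformly over tight initial laws. So $P$ is the tail of the equilibrium environment of $F_n$. Proposition 2.1 now gives
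$$\lim_{n\to\infty}\lim_{N\to\infty}\mathbb E\|s^N(t)-s^*\|_\infty=0\quad\text{in equilibrium}.\tag{8.1}$$

Let $\mathbb P$ be the law of the stationary network on the whole time line. Let $\mathbb P_\varepsilon$ be the law obtained by multiplying the arrival rates by $1+\varepsilon g_j(t)\in[1/2,2]$ during $[0,1]$. Set $\lambda^N=\Lambda(s^N)$, multiplied by the same factors.

The empirical state of the network does not belong to $X$, so we use a substitute. For each realization, regard $\lambda^N$ as a deterministic function. Let $x(t)\in X$ be the law of the $F_0$ queue with these rates for $t\ge0$, started from $x^*$. For $t<0$, this queue is stationary with rates $\lambda^*$. Let $\tilde s(t)$ be the tail of $x(t)$, and set
$$e_m=\int_m^{m+1}\|s^N(t)-\tilde s(t)\|_\infty\,dt .$$

**Proposition 8.1.** *For each $\eta>0$, there are $\delta>0$ and $n_0$, not depending on $\varepsilon$, with the following property. For $n\ge n_0$ and large $N$, with $\mathbb P_\varepsilon$-probability at least $9/10$, we have $e_m\le\eta$ for every integer $m\in[0,e^{\delta N}]$ for which $s_{K+1}^N\le\theta$ throughout $[0,m]$.*

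We first deduce the theorem.

*Proof of Theorem 1.4.* For $m\ge1$, $x(m+1)=\Phi_h(x(m))$ with $\|h\|_{L^1}\le Ce_m$. The same holds for $m=0$, apart from the factors $1+\varepsilon g$.

The fraction $s_{K+1}^N$ increases only at points of the Poisson processes. For fixed $\tau>0$ and small $\delta$, with probability tending to $1$, every interval of length $\tau$ in $[-1,e^{\delta N}+1]$ contains at most $8D\tau N/q$ points. Take $\tau$ small. On this event, $x(m)\in\mathcal U$ and smallness of $e_{m-1}$ and $e_m$ extend the bound $s^N_{K+1}\le\theta$ to $[m,m+1]$. The term $e_{-1}$ is small by (8.1). So Proposition 8.1 can be applied inductively for as long as $x(m)\in\mathcal U$.

We choose the constants in the following order.

1. Choose $\eta_0$ small enough for this induction, and so that $x(m)\in\mathcal T$ and $e_m\le\eta_0$ imply $x(m+1)\in\mathcal T$. This is possible by Proposition 7.1(b). Let $\delta$ correspond to $\eta_0$, and set $M=\lfloor e^{\delta N}\rfloor$.
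2. The total arrival rate is at most $N/q$, so $\mathbb E[(d\mathbb P_\varepsilon/d\mathbb P)^2]\le e^{C\varepsilon^2N}$, with $C$ independent of $n$. Choose $\varepsilon$ with $C\varepsilon^2\le\delta/2$, and small enough for Proposition 7.1(c). The perturbed orbit is in the interior of $\mathcal T$ at some time $m_0\ge1$.
3. Choose $\eta_1\le\eta_0$ so that $e_m\le\eta_1$ for all $m<m_0$ implies $x(m)\in\mathcal U$ for $m\le m_0$, and $x(m_0)\in\mathcal T$.
4. Take $n$ large, and then $N$ large.

Applying Proposition 8.1 with both $\eta_0$ and $\eta_1$, we obtain
$$\mathbb P_\varepsilon\big(x(m)\in\mathcal T\text{ for }m_0\le m\le M\big)\ge2/3.\tag{8.2}$$

For an integer $L_1$ and $\eta_2>0$, let $G_m$ be the event that
$$\int_{m-L_1}^m\|s^N(t)-s^*\|_\infty\,dt\le\eta_2 .$$
If $G_m$ occurs, $m-L_1\ge m_0$ and $x(m-L_1)\in\mathcal T$, then
$$x(m)-x^*=\mathsf P^{L_1}\big(x(m-L_1)-x^*\big)+O(\eta_2).$$
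By Proposition 7.1(a), we can fix $L_1$ large, and then $\eta_2$ small, so that this forces $x(m)\notin\mathcal T$. These choices do not depend on $n$. Set $m_1=m_0+L_1$ and
$$E=G_0\cap\bigcap_{m=m_1}^MG_m^c .$$
By (8.1) and (8.2), $\mathbb P_\varepsilon(E)\ge1/2$.

The time shifts of $E$ by the multiples of $m_1$ in $[0,M]$ are disjoint. By stationarity, $\mathbb P(E)\le m_1/M$. The Cauchy–Schwarz inequality now gives
$$\tfrac14\le\mathbb P_\varepsilon(E)^2\le e^{\delta N/2}\,m_1/\lfloor e^{\delta N}\rfloor,$$
which is false for large $N$. ∎

### Demonstration of Proposition 8.1

The errors in Lemma 2.1 would accumulate over an exponentially long time. We avoid this by showing that a queue with prescribed rates forgets its past.

*Proof of Proposition 8.1.* Consider a queue whose arrival rates at levels above $K$ are at most $\vartheta$. This holds for all the queues considered here while $s^N_{K+1}\le\theta$. Call a point *special* if its height is at most $\vartheta$ or its size exceeds $2$. Initial jobs also count as special. Other jobs are accepted only at levels at most $K$, so their total work in the queue never exceeds $K'=2K+2$.

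Let $V$ be the workload of the M/G/1 queue that has the same initial workload and receives every special point, with its size increased by $K'$. The time until the last special job now present departs is at most $V$, since this time increases by at most $K'$ plus the size at each special arrival. There are two consequences.

- The workload of the queue is at most $V+K'$.
- If $V(t)=0$ and there are no points in $(t,t+K']$, then the queue is empty at time $t+K'$, whatever its rates. We call this a *clearing*.

For large $n$, and for $F_0$, the load of $V$ is at most $1/2$, and its job sizes are uniformly integrable. Fix a small $\eta'>0$. By the Pollaczek–Khinchine formula, there is $W_0$, independent of $n$, such that the stationary version of $V$ exceeds $W_0$ with probability at most $\eta'$. The mean time for $V$ to reach $0$ is at most twice its initial value. So there is also $L$, independent of $n$, such that a clearing occurs within time $L$, with probability at least $1-\eta'$, from any workload at most $W_0+K'$.

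In the network, start such a process $V_i$ for each queue $i$ at a time $-L'$. The equilibrium workloads are tight in $N$. So we can choose $L'$, depending on $n$, such that with probability at least $0.99$, all but $\eta'N$ of the $V_i$ have reached $0$ by time $-L$. From then on, these lie below their stationary versions, which are independent over $i$.

By (8.1) and the count of points used above, for large $n$ and then large $N$, the following hold with probability at least $0.99$:
$$s_{K+1}^N\le\theta\ \text{ on }[-L',0],\qquad\int_{-L}^0\|\lambda^N-\lambda^*\|_\infty\,dt\le\eta'.$$
(For the first, recall that $s^N_{K+1}$ converges in probability to a constant less than $\theta$.)

Now let $m$ be as in the proposition. On the preceding events, Hoeffding's inequality shows that, outside an event of exponentially small probability, at most $3\eta'N$ queues have workload greater than $W_0+K'$ at time $m-L$. Let $\mu$ be the empirical law of the queues at that time. We compare $s^N$ successively with the tails of the following queues, each started at time $m-L$ with the prescribed rates $\lambda^N$:

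1. the $F_n$ queue with initial law $\mu$;
2. the $F_n$ queue started empty;
3. the $F_0$ queue started empty.

All distances are in $L^1([m,m+1];\ell^\infty)$.

Apply Lemma 2.1 on $[m-L,m+1]$, conditionally on the state at $m-L$. With (2.2), it shows that $s^N$ is within $\eta'$ of the tail of queue 1, outside an event of exponentially small probability. Queues 1 and 2 agree after a clearing, so their tails are within $4\eta'$. In the same way, using the stationary version of $V$ for $F_0$ and using (2.2) at negative times, the tail of queue 3 is within $3\eta'$ of $\tilde s$.

To compare queues 2 and 3, give them the same arrival times and heights, and couple the sizes so that they converge almost surely as $n\to\infty$. There are finitely many points in the interval, and almost surely no two of their times differ by an integer. Every departure time of queue 3 is the time of a point plus a nonnegative integer. By induction over the points, for large $n$ the two queues accept the same jobs, and their departure times differ by $o(1)$. This holds simultaneously for all choices of rates. So their tails are within $\eta'$ for $n\ge n_0$.

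Altogether, $e_m\le9\eta'$. The exponents of the two exceptional probabilities depend only on $\eta'$, $L$, $D$ and $q$, and not on $n$, $m$ or $\varepsilon$. Take $\eta'=\eta/9$, take $\delta$ smaller than both exponents, and sum over $m\le e^{\delta N}$. ∎
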